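\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\mres}{\mathbin{\llcorner}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\gr}{\mathrm{graph}}

\title{Ellipticity and Quasiconvexity in the Plateau Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a continuous integrand of small oscillation is elliptic in the sense of Almgren if and only if its parametric Lagrangian is quasiconvex in the sense of Morrey. This holds in every dimension and codimension and involves no derivative of the integrand. The proof replaces an arbitrary competitor by the weak limit of a quasiminimizing sequence, which can then be smoothed. For these integrands, we deduce a necessary and sufficient condition for the direct method. We also prove that every quasiconvex Lagrangian comes from an elliptic integrand, on any bounded set of gradients and up to an additive constant. In particular, there are real-analytic uniformly elliptic integrands which are not polyconvex.
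\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background}
The anisotropic Plateau problem asks for a $d$-dimensional set $S\subset\R^n$ which spans a given boundary and minimizes
\begin{equation*}
\II_\Phi(S)=\int_S\Phi(T_xS)\dd\HH^d(x).
\end{equation*}
Here $\Phi$ is a positive continuous function on the Grassmannian $G(d,n)$. The basic assumption of the theory is the \emph{ellipticity} of Almgren \cite{A1,A2}: a flat disk must have the least energy among the compact sets which do not retract onto its boundary. Some form of it underlies the existence and regularity theorems of Almgren, the existence theorem of Fang \cite{Fang}, the limiting theorem of David \cite{David} and the direct method of Labourie \cite{Lab}.

This assumption is itself a Plateau problem, and its competitors are wild. They can be singular or non-orientable, they need not carry an integral current with the right boundary, and they are counted without multiplicity. In codimension one, ellipticity amounts to the convexity of $\Phi$ as a function of the normal. In higher codimension, characterizing the elliptic integrands is an old problem, and even convexity on $\Lambda^d\R^n$ gives no calibration for such competitors. We recall what is known (see \cite{DeRosa} for a recent survey).

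Almgren showed that the integrands which are $C^2$-close to the area are elliptic \cite[IV.1(7)]{A2}. De Philippis, De Rosa and Ghiraldin introduced the \emph{atomic condition}, which characterizes the validity of Allard's rectifiability theorem \cite{DDG}. De Rosa and Kolasi\'nski proved that it implies ellipticity \cite{DK}, and De Rosa and Tione verified it in a $C^2$-neighborhood of the area \cite{DT}. The atomic condition forces strict polyconvexity \cite{DLY}, and the converse fails \cite{JKL}. Other elliptic integrands can be assembled from Jacobians of linear projections. To our knowledge, all the known examples are polyconvex.

More is known when the competitors are oriented and have multiplicities. Burago and Ivanov proved that ellipticity among chains with real coefficients is equivalent to polyconvexity \cite{BI}. This was extended to multigraphs in \cite{DLY} and to the uniform conditions in \cite{Les}. Burago and Ivanov also found a non-polyconvex function of oriented planes in $\R^4$ which is elliptic among oriented surfaces. These results do not apply to the sets of Almgren.

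For maps, the corresponding assumption is the \emph{quasiconvexity} of Morrey \cite{Morrey}. It compares a flat disk only with parametrized disks, so it follows from ellipticity. This paper is about the converse.

\subsection{Main Results}
\textbf{Notation} We fix integers $2\le d<n$ and set $m=n-d$. We write $\R^n=\R^d\times\R^m$, we identify $\R^d$ with $P=\R^d\times\{0\}$ and we denote by $\pi$ the projection onto $P$. The word \emph{periodic} refers to the lattice $\Z^d\subset P$. Balls are open and $\|A\|$ is the operator norm. An \emph{integrand} is a continuous function $\Phi\colon G(d,n)\to\mathopen]0,\infty\mathclose[$. Its \emph{parametric} and \emph{non-parametric Lagrangians} are
\begin{align*}
F_\Phi(A)&=\Phi(\mathrm{Im}\,A)\sqrt{\det(A^TA)}&&\text{for }A\in\R^{n\times d},\\
f_\Phi(A)&=\Phi(\gr(A))\,J(A)&&\text{for }A\in\R^{m\times d},
\end{align*}
where $J(A)=\sqrt{\det(\mathrm{id}+A^TA)}$ and $F_\Phi(A)=0$ if $A$ has rank $<d$.

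We prove two theorems. Their full versions are Theorems \ref{thm_equiv} and \ref{thm_ext}, and the terminology is fixed in subsection \ref{sub_defi}.

\begin{thm*}[Equivalence theorem]
There exists $\kappa_n>1$, depending only on $n$, with the following property. An integrand $\Phi$ such that $\max\Phi\le\kappa_n\min\Phi$ is elliptic if and only if $F_\Phi$ is quasiconvex.
\end{thm*}

This characterizes ellipticity in a $C^0$-neighborhood of the area. The neighborhood contains elliptic and non-elliptic integrands, as well as degenerate and crystalline ones. Inside it, no competitor can beat a flat disk unless a parametrized disk does. In particular, every norm on $\Lambda^d\R^n$ which is close enough to the Euclidean norm is elliptic (Corollary \ref{cor_norm}). Moreover, quasiconvexity is exactly the condition under which the direct method of \cite{Lab} is valid for these integrands (Corollary \ref{cor_direct}).

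The proof starts from a competitor $S$ and has three steps.
\begin{enumerate}
\item Minimize an \emph{isotropic} area whose weight is $1$ on $S$ and $\kappa$ elsewhere. The limiting theorem of \cite{Lab} gives a $\kappa$-quasiminimal set $E$. Its energy is at most that of $S$, for all integrands $1\le\Phi\le\kappa$ at once.
\item Show that $E$ is flat at every point and every scale if $\kappa$ is close to $1$.
\item Approximate $E$ in energy by smooth embedded copies of $\R^d$.
\end{enumerate}
The idea of producing a quasiminimal set with such a weight is due to David and Semmes \cite{DS}. The second step is analogous to a theorem of Ambrosio and Paolini for boundaries \cite{AP}. The third is a variant of the smoothing procedures of Reifenberg \cite{Reif} and Semmes \cite{Semmes}. The constant $\kappa_n$ comes from a compactness argument, and we do not characterize the elliptic integrands of large oscillation.

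Our second theorem has no smallness assumption. It describes what an elliptic integrand can look like on graphs.

\begin{thm*}[Extension theorem]
Let $f\colon\R^{m\times d}\to\R$ be quasiconvex and let $R>0$. For every large enough constant $M$, there exists an elliptic integrand $\Phi$, as smooth as $f$, such that
\begin{equation*}
f_\Phi(A)=M+f(A)\quad\text{whenever }\|A\|\le R.
\end{equation*}
The graphs of the $R$-Lipschitz minimizers of $\int f(Du)$ on convex domains solve the Plateau problem for $\Phi$.
\end{thm*}

We deduce that, in every dimension and codimension $\geq 2$, uniform ellipticity implies neither polyconvexity nor the atomic condition (Corollary \ref{cor_poly}).

\subsection{Main Definitions}\label{sub_defi}
\subsubsection{Spanning Sets and Quasiminimal Sets}
\begin{defi}[Spanning set]
Let $\Gamma\subset\R^n$ be homeomorphic to $\mathbf{S}^{d-1}$. A compact set $S$ \emph{spans} $\Gamma$ if $\Gamma\subset S$, $\HH^d(S)<\infty$ and there is no continuous retraction of $S$ onto $\Gamma$.
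\end{defi}

The spanning condition enters our proofs through the next lemma.

\begin{lem}\label{lem_onto}
Let $\Omega\subset\R^d$ be a bounded convex open set, let $u\colon\R^d\to\R^m$ be Lipschitz and let $S$ span $\gr(u|_{\partial\Omega})$. Let $\hat S$ be either
\begin{enumerate}[label=(\alph*)]
\item $S\cup\gr(u|_{\R^d\setminus\Omega})$, or
\item $(S+\Z^d)\cup(P\setminus(\Omega+\Z^d))$, provided that $u=0$ and $S\subset B(0,\frac14)$.
\end{enumerate}
Then every continuous map $g\colon\hat S\to\R^d$ such that $g-\pi$ is bounded is onto. In particular, $\Omega\subset\pi(S)$.
\end{lem}
\begin{proof}
Let $\Gamma=\gr(u|_{\partial\Omega})$. The image of the restriction map $\check H^{d-1}(S;\Z)\to\check H^{d-1}(\Gamma;\Z)=\Z$ is $q\Z$ for some $q\ge0$. As $\HH^{d+1}(S)=0$, the topological dimension of $S$ is at most $d$. If we had $q=1$, Hopf's extension theorem would extend a homeomorphism $\Gamma\to\mathbf S^{d-1}$ to $S$, and $S$ would retract onto $\Gamma$ (see \cite[Chapters VII and VIII]{HW} for these two facts). Hence $q\ne1$, and every continuous map $S\to\mathbf S^{d-1}$ has a degree in $q\Z$ on $\Gamma$.

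Assume that $g$ misses a point $z$ and let $h=(g-z)/|g-z|$. Take a large cube $[-N-\frac12,N+\frac12]^d$, with $N$ an integer. The map $x\mapsto h(x,u(x))$ is defined on this cube minus $\Omega$, or minus finitely many translates of $\Omega$ in case (b). It has degree $1$ on the boundary of the cube because $g-\pi$ is bounded. This degree is also the sum of the degrees on the boundaries of the holes, which belong to $q\Z$. This is a contradiction.
\end{proof}

A \emph{deformation} in a ball $B$ is a Lipschitz map $f\colon\R^n\to\R^n$ such that $f(B)\subset B$ and $W_f=\{x\mid f(x)\ne x\}$ is relatively compact in $B$.

\begin{defi}[Quasiminimal set]
A closed, $\HH^d$ locally finite set $E\subset\R^n$ is \emph{$\kappa$-quasiminimal at scale $s$} if
\begin{equation*}
\HH^d(E\cap W_f)\le\kappa\,\HH^d(f(E\cap W_f))
\end{equation*}
for all deformations $f$ in balls of radius $\le s$. It is \emph{coral} if it is the support of $\HH^d\mres E$.
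\end{defi}

We need the following results of Labourie \cite[Propositions 3.1, 3.2 and Theorem 3.3]{Lab}. We state them for the energy $\HH^d$ in $\R^n$ with an empty boundary, and we let the parameter $h$ of \cite{Lab} tend to $0$.

\begin{thm}[Labourie]\label{thm_lab}
Fix $1\le\kappa\le2$ and $s>0$.
\begin{enumerate}[label=(\roman*)]
\item Let $E$ be coral and $\kappa$-quasiminimal at scale $s$. Then $E$ is rectifiable and $C^{-1}r^d\le\HH^d(E\cap B(x,r))\le Cr^d$ for $x\in E$ and $r\le C^{-1}s$, where $C$ depends only on $n$.
\item Let $(E_i)$ be closed, $\HH^d$ locally finite sets such that $\HH^d\mres E_i\rightharpoonup\mu$. Assume that there exists $\varepsilon_i\to0$ such that
\begin{equation*}
\HH^d(E_i\cap W_f)\le\kappa\,\HH^d(f(E_i\cap W_f))+\varepsilon_i
\end{equation*}
for all deformations $f$ in balls of radius $\le s$. Then $E=\mathrm{spt}(\mu)$ is $\kappa$-quasiminimal at scale $s$ and $\HH^d\mres E\le\mu\le\kappa\,\HH^d\mres E$. In particular, $E$ is coral.
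\end{enumerate}
\end{thm}

\subsubsection{The Integrands}
Let $S$ be a Borel set of finite $\HH^d$ measure, with rectifiable part $S_r$ and purely unrectifiable part $S_u$. We set
\begin{equation*}
\II_\Phi(S)=\int_{S_r}\Phi(T_xS)\dd\HH^d(x)+(\max\Phi)\,\HH^d(S_u).
\end{equation*}
With the value $\infty$ on the other Borel sets, $\II_\Phi$ is a measure which lies between $(\min\Phi)\HH^d$ and $(\max\Phi)\HH^d$.

\begin{defi}[Ellipticity]
An integrand $\Phi$ is \emph{elliptic} if there exists $c\ge0$ such that
\begin{equation}\label{eq_ell}
\II_\Phi(S)-\II_\Phi(D)\ge c\left(\HH^d(S)-\HH^d(D)\right)
\end{equation}
for every flat $d$-disk $D$ and every rectifiable set $S$ spanning $\partial D$. It is \emph{uniformly elliptic} if one can take $c>0$.
\end{defi}
The right-hand side is non-negative by Lemma \ref{lem_onto}. The case $c>0$ is the one used in Almgren's regularity theory.

\begin{defi}[Quasiconvexity]
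A continuous function $F\colon\R^{N\times d}\to\R$ is \emph{quasiconvex} if there exists $\gamma\ge0$ such that
\begin{equation*}
\int_\Omega\left(F(A+D\varphi)-F(A)\right)\dd x\ge\gamma\int_\Omega|D\varphi|^2\dd x
\end{equation*}
for all $A$ and all Lipschitz maps $\varphi$ vanishing on $\partial\Omega$. It is \emph{strongly quasiconvex} if one can take $\gamma>0$.
\end{defi}
The definition does not depend on the bounded open set $\Omega$. On $[0,1]^d$, one can also use periodic test maps $\varphi$ (see \cite[Chapter 5]{Dac}). Finally, an integrand $\Phi$ is \emph{polyconvex} if the function $\xi\mapsto|\xi|\,\Phi(\mathrm{span}\,\xi)$, defined on simple $d$-vectors, has a convex $1$-homogeneous extension to $\Lambda^d\R^n$.

\begin{lem}\label{lem_easy}
If $\Phi$ is elliptic, then $F_\Phi$ and $f_\Phi$ are quasiconvex.
\end{lem}
\begin{proof}
There is nothing to check at a matrix where $F_\Phi$ vanishes. Let $A$ have rank $d$, let $D$ be the unit disk of $\mathrm{Im}\,A$ and let $\Omega=A^{-1}(D)$. If $u$ is Lipschitz and $u=A$ on $\partial\Omega$, then $u(\overline\Omega)$ spans $\partial D$ by Brouwer's theorem. The area formula gives
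\begin{equation*}
\int_\Omega F_\Phi(Du)\dd x\ge\II_\Phi(u(\overline\Omega))\ge\II_\Phi(D)=\LL^d(\Omega)F_\Phi(A).
\end{equation*}
The maps $x\mapsto(x,v(x))$ yield the statement for $f_\Phi$.
\end{proof}

\section{Quasiminimal Sets of Small Constant}
In this section, $C$ stands for various constants that depend only on $n$.

\subsection{Propagation of Flatness}
Let $E$ be closed and $\HH^d$ locally finite. For $x\in E$, $r>0$ and $V\in G(d,n)$, we set $E_{x,r}=r^{-1}(E-x)$ and
\begin{equation*}
\alpha_V(x,r)=\sup_\varphi\left|\int_{E_{x,r}}\varphi\dd\HH^d-\int_V\varphi\dd\HH^d\right|,\qquad\alpha(x,r)=\min_V\alpha_V(x,r).
\end{equation*}
The supremum runs over the $1$-Lipschitz functions which vanish outside $B(0,4)$. Using the test functions $\lambda\varphi(\cdot/\lambda)$, we see that
\begin{equation}\label{eq_scale}
\alpha(x,\lambda r)\le\lambda^{-d-1}\alpha(x,r)\quad\text{for }0<\lambda\le1.
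\end{equation}

\begin{lem}\label{lem_allard}
There exist $\delta_0>0$ and $C_0\ge1$, depending only on $n$, with the following property. Let $E$ be coral and $1$-quasiminimal at scale $1$. If $0\in E$ and $\alpha(0,1)\le\delta_0$, then $\alpha(0,\lambda)\le C_0\lambda^{1/2}$ for all $0<\lambda\le1$.
\end{lem}
\begin{proof}
The set $E$ is rectifiable and its area does not decrease along flows supported in small balls. Thus it defines a stationary varifold of multiplicity one. Let $\omega_d$ be the measure of the unit $d$-disk. The test function $\min\{t,(1+t-|x|)_+\}$ with $t=\sqrt{\delta_0}$ gives
\begin{equation*}
\HH^d(E\cap B(0,1))\le\omega_d(1+t)^d+t.
\end{equation*}
If $\delta_0$ is small, Allard's regularity theorem \cite[Section 8]{Allard} applies. It says that in $B(0,C^{-1})$, the set $E$ is the graph of a $C^1$ function $h$ over $T_0E$ with $|Dh(y)|\le C|y|^{1/2}$. This proves the estimate when $4\lambda\le C^{-1}$. The other values of $\lambda$ are covered by (\ref{eq_scale}).
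\end{proof}

When $\kappa>1$, the flatness need not improve at small scales, but it persists.

\begin{prop}\label{prop_flat}
For every $0<\tau\le1$, there exist $1<\kappa\le2$ and $0<\delta\le\tau$, depending only on $n$ and $\tau$, with the following property. Let $E$ be coral and $\kappa$-quasiminimal at scale $s$. If $x\in E$ and $\alpha(x,s)\le\delta$, then $\alpha(x,r)\le\tau$ for all $0<r\le s$.
\end{prop}
\begin{proof}
We define $\lambda_0$, $\delta$ and $\theta$, in this order, by
\begin{equation*}
C_0\lambda_0^{1/2}=\tfrac\tau2,\qquad\delta=\min\{\delta_0,\tau\lambda_0^{d+1}\},\qquad C_0\theta^{1/2}=\tfrac\delta2.
\end{equation*}
We claim that if $\kappa$ is close enough to $1$, then for $x\in E$ and $r\le s$,
\begin{equation}\label{eq_claim}
\alpha(x,r)\le\delta\implies\alpha(x,\lambda r)\le C_0\lambda^{1/2}+\tfrac\delta2\quad\text{for all }\theta\le\lambda\le1.
\end{equation}
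Otherwise, after translating and rescaling, there are coral sets $E_i\ni0$ which are $\kappa_i$-quasiminimal at scale $1$, with $\kappa_i\to1$, and which violate (\ref{eq_claim}) for $x=0$ and $r=1$. By Theorem \ref{thm_lab}(i), a subsequence of $(\HH^d\mres E_i)$ converges to a measure $\mu$ whose support $E_\infty$ contains $0$. We apply Theorem \ref{thm_lab}(ii) with every $\kappa>1$. It follows that $\mu=\HH^d\mres E_\infty$ and that $E_\infty$ is $1$-quasiminimal at scale $1$.

The functions $\lambda^{-d}\varphi(\cdot/\lambda)$, where $\varphi$ is a test function and $\theta\le\lambda\le1$, form a compact family for the uniform norm. So the numbers $\alpha(0,\lambda)$ of $E_i$ converge to those of $E_\infty$, uniformly in $\lambda\in[\theta,1]$. This contradicts Lemma \ref{lem_allard} for $E_\infty$, and the claim follows.

Now assume that $\alpha(x,r)\le\delta$ for some $r\le s$. We have $\alpha(x,\lambda r)\le\tau$ for $\lambda_0\le\lambda\le1$ by (\ref{eq_scale}), and for $\theta\le\lambda\le\lambda_0$ by (\ref{eq_claim}). Moreover, (\ref{eq_claim}) gives $\alpha(x,\theta r)\le\delta$. We conclude by induction on the radii $r=\theta^ks$.
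\end{proof}

\subsection{Smoothing}
We denote by $Q=[0,1[^d\times\R^m$ the fundamental domain of the lattice and we set $r_0=\frac14$.

\begin{prop}\label{prop_smooth}
There exists $0<\tau\le1$, depending only on $n$, with the following property. Let $E\subset\R^d\times\overline B(0,r_0/4)$ be a closed, periodic, $\HH^d$ locally finite, rectifiable set such that $\pi(E)=\R^d$. Assume that for all $x\in E$,
\begin{equation*}
\alpha_P(x,r_0)\le\tau\qquad\text{and}\qquad\alpha(x,r)\le\tau\ \text{ for }0<r\le r_0.
\end{equation*}
Then there are smooth embeddings $u_r\colon\R^d\to\R^n$, $0<r\le r_0$, such that $u_r-\mathrm{id}$ is periodic and, for every integrand $\Phi$,
\begin{equation*}
\lim_{r\to0}\int_{[0,1]^d}F_\Phi(Du_r)\dd x=\II_\Phi(E\cap Q).
\end{equation*}
\end{prop}
\begin{proof}
We fix a smooth radial function $\rho\ge0$, supported in $B(0,1)$, whose integral on every linear $d$-plane is $1$. For $z\in\R^n$ and $0<r\le r_0$, we consider the measure
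\begin{equation*}
r^{-d}\rho\left(\tfrac{\cdot\,-z}{r}\right)\HH^d\mres E.
\end{equation*}
Let $a(z,r)$ be its mass. When $a(z,r)>\frac12$, we normalize it to a probability measure, with barycenter $b(z,r)$ and covariance matrix $r^2\Lambda(z,r)$. Let $q(z,r)$ be the orthogonal projection onto the sum of the eigenspaces for the $m$ smallest eigenvalues of $\Lambda(z,r)$. Step 1 shows that it is well defined. We set
\begin{equation*}
G(z,r)=r^{-1}q(z,r)(z-b(z,r)),\qquad\Sigma_r=\{z\mid a(z,r)>\tfrac12,\ G(z,r)=0\}.
\end{equation*}
Note that $a(z,r)>\frac12$ implies $\mathrm d(z,E)<r$.

\emph{Step 1. Let $x\in E$ and assume that $\alpha_V(x,r)\le t\le\tau$. We show that in $B(0,2)$, the set $r^{-1}(\Sigma_r-x)$ coincides with the graph of a smooth function $h\colon V\cap B(0,\frac52)\to V^\perp$ such that $\|h\|_{C^1}\le Ct$. Moreover, $|a-1|\le Ct$ on this part of $\Sigma_r$.}

We can assume $x=0$ and $r=1$, and we work with $z\in B(0,3)$. The mass and the first two moments of our measure are integrals over $E$ of smooth functions supported in $B(0,4)$. So are their derivatives in $z$. Hence, in $C^1(B(0,3))$, they differ by at most $Ct$ from the same quantities computed with $V$ in place of $E$.

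For $V$, the measure is radial around the orthogonal projection $p_V(z)$. Its barycenter is $p_V(z)$ and its covariance is $\lambda(z)p_V$ for some scalar $\lambda(z)$. As $\rho$ is bounded, we have $\lambda(z)\ge C^{-1}$ whenever the mass is $\geq\frac14$. The mass equals $1$ when $z\in V$.

We take $\tau$ small. On $\{a>\frac12\}$, the matrix $\Lambda$ then has $d$ eigenvalues $\ge C^{-1}$ and $m$ eigenvalues $\le Ct$. This gap shows that $q$ and $G$ are well defined and smooth in $(z,r)$, and that
\begin{equation}\label{eq_G}
\|q-p_{V^\perp}\|+|G-p_{V^\perp}(z)|+\|D_zG-p_{V^\perp}\|\le Ct.
\end{equation}
Since $G$ belongs to the image of $q$, on which $p_{V^\perp}$ is injective, the equation $G=0$ is equivalent to $p_{V^\perp}G=0$. By (\ref{eq_G}), its solutions lie within distance $Ct$ of $V$, so they satisfy $|a-1|\le Ct$.

There exists $0<c\le\frac12$, depending only on $n$, such that $a>\frac12$ within distance $c$ of $V$. For $v\in V\cap B(0,\frac52)$, the map $y\mapsto y-p_{V^\perp}G(v+y,1)$ is a contraction of $V^\perp\cap\overline B(0,c)$ into itself. Its fixed point is $h(v)$. The implicit function theorem gives the smoothness of $h$ and the bound.

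\emph{Step 2. We parametrize $\Sigma_r$.} We start with $r=r_0$. Every fiber of $\pi$ contains a point $x\in E$, and the points of $\Sigma_{r_0}$ in this fiber are at distance $<\frac32r_0$ from $x$. By step 1 with $V=P$, the set $\Sigma_{r_0}$ is the graph of a smooth periodic function on $\R^d$. This defines $u_{r_0}$.

Next, we consider $\mathcal M=\{(z,r)\mid0<r\le r_0,\ z\in\Sigma_r\}$. It is locally the zero set of a smooth map $p_{V^\perp}G$ whose differential in $z$ is onto $V^\perp$. So $\mathcal M$ is a smooth manifold with boundary, and the coordinate $r$ has no critical point on it. As $a\ge\frac34$ on $\mathcal M$, it is closed in $\R^n\times\mathopen]0,r_0]$. Each set $\mathcal M\cap\{r\ge r_1\}$ is therefore compact modulo $\Z^d$. The flow on $\mathcal M$ of the periodic vector field $-\nabla r/|\nabla r|^2$ gives diffeomorphisms $\Sigma_{r_0}\to\Sigma_r$ which commute with the lattice translations. We compose them with $u_{r_0}$ to define $u_r$. By the area formula and periodicity,
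\begin{equation*}
\int_{[0,1]^d}F_\Phi(Du_r)\dd x=\II_\Phi(\Sigma_r\cap Q).
\end{equation*}

\emph{Step 3. We pass to the limit.} For $x\in E$, let
\begin{equation*}
g_r(x)=\int_{\Sigma_r}\frac{\Phi(T_z\Sigma_r)}{a(z,r)}\,r^{-d}\rho\left(\frac{x-z}{r}\right)\dd\HH^d(z).
\end{equation*}
The Fubini theorem, the periodicity and the definition of $a$ give
\begin{equation*}
\int_{E\cap Q}g_r\dd\HH^d=\II_\Phi(\Sigma_r\cap Q).
\end{equation*}
Step 1 shows that $g_r\le C\max\Phi$. As $E$ is rectifiable, we have $\alpha_{T_xE}(x,r)\to0$ for $\HH^d$-a.e.\ $x\in E$. At such a point, step 1 applies with $V=T_xE$ and $t\to0$, so $g_r(x)\to\Phi(T_xE)$. We conclude by dominated convergence.
\end{proof}

\section{Ellipticity and Quasiconvexity}
\subsection{Integrands of Small Oscillation}
\begin{thm}[Equivalence Theorem]\label{thm_equiv}
There exists $\kappa_n>1$, depending only on $n$, such that for every integrand $\Phi$ with $\max\Phi\le\kappa_n\min\Phi$, the following conditions are equivalent:
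\begin{enumerate}[label=(\roman*)]
\item $\Phi$ is elliptic;
\item $F_\Phi$ is quasiconvex;
\item $\II_\Phi(S)\ge\II_\Phi(D)$ for every flat disk $D$ and every set $S$ spanning $\partial D$, rectifiable or not.
\end{enumerate}
\end{thm}
\begin{proof}
The implication (iii)$\Rightarrow$(i) is trivial and (i)$\Rightarrow$(ii) is Lemma \ref{lem_easy}. We prove (ii)$\Rightarrow$(iii).

Let $\tau$ be given by Proposition \ref{prop_smooth}. Let $\kappa$ and $\delta$ be given by Proposition \ref{prop_flat} for this $\tau$, and set $\kappa_n=\kappa$. We can assume that $1\le\Phi\le\kappa$ and that $D$ is an open disk of $P$ centered at $0$. The inequality in (iii) is invariant under dilations. So we can also assume that
\begin{equation*}
S\subset B(0,\eta)\quad\text{and}\quad\HH^d(S)\le\eta,
\end{equation*}
where $0<\eta\le r_0/4$ will be chosen in step 2. Let
\begin{equation*}
\hat S=(S+\Z^d)\cup(P\setminus(D+\Z^d))\quad\text{and}\quad H=\R^d\times\overline B(0,\eta).
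\end{equation*}
For a periodic Borel set $E$, we write $|E|=\HH^d(E\cap Q)$.

\emph{Step 1. We build a periodic coral set $E\subset H$ which is $\kappa$-quasiminimal at scale $r_0$, such that $\pi(E)=\R^d$ and}
\begin{equation}\label{eq_gain}
\kappa\,|E\setminus\hat S|\le|\hat S\setminus E|.
\end{equation}
Let $\mathcal C$ be the class of sets $g(\hat S)$, where $g\colon\R^n\to\R^n$ is Lipschitz and $g-\mathrm{id}$ is periodic. These sets are closed, periodic and $\HH^d$ locally finite. They project onto $\R^d$, by Lemma \ref{lem_onto}(b) applied to $\pi\circ g$. We define $w=1$ on $\hat S$, $w=\kappa$ elsewhere and
\begin{equation*}
\mathcal A(E)=\int_{E\cap Q}w\dd\HH^d.
\end{equation*}
Let $(E_i)$ be a minimizing sequence for $\mathcal A$ in $\mathcal C$ and let $\varepsilon_i=\mathcal A(E_i)-\inf_{\mathcal C}\mathcal A$. The nearest point projection onto $H$ is $1$-Lipschitz and moves only points where $w=\kappa$. It does not increase $\mathcal A$, so we can assume $E_i\subset H$. Up to a subsequence, $\HH^d\mres E_i$ converges to a periodic measure $\mu$.

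Let $f$ be a deformation in a ball of radius $\le r_0$. The lattice translates of this ball are disjoint. Repeating $f$ in each of them, we turn $E_i$ into a set $E_i'\in\mathcal C$. As $1\le w\le\kappa$,
\begin{equation*}
\mathcal A(E_i)-\varepsilon_i\le\mathcal A(E_i')\le\mathcal A(E_i)-\HH^d(E_i\cap W_f)+\kappa\,\HH^d(f(E_i\cap W_f)).
\end{equation*}
By Theorem \ref{thm_lab}(ii), the set $E=\mathrm{spt}(\mu)$ is coral and $\kappa$-quasiminimal at scale $r_0$, and $\HH^d\mres E\le\mu$.

For every closed ball $K\subset\R^d$, the set $H\cap\pi^{-1}(K)$ is compact and its intersection with $E_i$ has measure $\ge\LL^d(K)$. Hence it has a positive $\mu$ measure and it meets $E$. Since $\pi(E)$ is closed, we get $\pi(E)=\R^d$.

The weight $w$ is lower semicontinuous because $\hat S$ is closed. Working in the compact quotient $H/\Z^d$, we deduce that
\begin{equation*}
\mathcal A(E)\le\int_Qw\dd\mu\le\liminf_i\mathcal A(E_i)\le\mathcal A(\hat S).
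\end{equation*}
This reads $|E\cap\hat S|+\kappa|E\setminus\hat S|\le|\hat S|$, which is (\ref{eq_gain}).

\emph{Step 2. We show that $E$ satisfies the assumptions of Proposition \ref{prop_smooth}.} By (\ref{eq_gain}), we have $|E|\le|\hat S|\le1+\eta$. As $\pi$ is $1$-Lipschitz and $\pi(E)=\R^d$, the image of $\HH^d\mres E$ under $\pi$ is $\LL^d+e$, where $e$ is a non-negative periodic measure of mass $\le\eta$ per period.

Let $x\in E$ and let $\varphi$ be a test function for $\alpha$. For $z\in E$, the values of $\varphi$ at $r_0^{-1}(z-x)$ and at $r_0^{-1}\pi(z-x)$ differ by at most $2\eta/r_0$. Both vanish if $|\pi(z-x)|\ge1$. It follows that $\alpha_P(x,r_0)\le C\eta$, where $C$ depends only on $n$. We choose $\eta$ so that $C\eta\le\delta$. Then Proposition \ref{prop_flat} gives $\alpha(x,r)\le\tau$ for all $r\le r_0$. Finally, $E$ is rectifiable by Theorem \ref{thm_lab}(i).

\emph{Step 3. We compare the energies.} Let $(u_r)$ be given by Proposition \ref{prop_smooth}. The quasiconvexity of $F_\Phi$, tested with the periodic maps $u_r-\mathrm{id}$, gives
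\begin{equation*}
\Phi(P)\le\lim_{r\to0}\int_{[0,1]^d}F_\Phi(Du_r)\dd x=\II_\Phi(E\cap Q).
\end{equation*}
As $\HH^d\le\II_\Phi\le\kappa\HH^d$, inequality (\ref{eq_gain}) implies $\II_\Phi(Q\cap E\setminus\hat S)\le\II_\Phi(Q\cap\hat S\setminus E)$. Therefore,
\begin{equation*}
\Phi(P)\le\II_\Phi(E\cap Q)\le\II_\Phi(\hat S\cap Q)\le\Phi(P)-\II_\Phi(D)+\II_\Phi(S).\qedhere
\end{equation*}
\end{proof}

An integrand $\Phi$ is uniformly elliptic if and only if $\Phi-c$ is elliptic for small $c>0$. So when $\max\Phi<\kappa_n\min\Phi$, uniform ellipticity is equivalent to the quasiconvexity of $F_{\Phi-c}$ for small $c>0$.

\subsection{Extension of Quasiconvex Lagrangians}
\begin{thm}[Extension Theorem]\label{thm_ext}
Let $f\colon\R^{m\times d}\to\R$ be quasiconvex and let $R>0$. There exists $M_0>0$ such that for all $M\ge M_0$, there is an elliptic integrand $\Phi$ with the following properties.
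\begin{enumerate}[label=(\roman*)]
\item We have $f_\Phi(A)=M+f(A)$ whenever $\|A\|\le R$.
\item If $f$ is of class $C^k$, $k\le\infty$, then so is $\Phi$.
\item If $f$ is strongly quasiconvex, then $\Phi$ is uniformly elliptic.
\item Let $\Omega\subset\R^d$ be a bounded convex open set. Let $u\colon\overline\Omega\to\R^m$ be an $R$-Lipschitz map which minimizes $\int_\Omega f(Du)$ among the Lipschitz maps with the same boundary values. Then $\gr(u)$ minimizes $\II_\Phi$ among all rectifiable sets spanning $\gr(u|_{\partial\Omega})$.
\end{enumerate}
\end{thm}

For $V\in G(d,n)$, we denote by $j(V)\in[0,1]$ the Jacobian of $\pi\colon V\to\R^d$. If $j(V)>0$, then $V$ is the graph of a matrix $A_V$, and $\|A_V\|\le J(A_V)=j(V)^{-1}$. Our integrand will be a perturbation of a multiple of $\max\{j,\theta\}$, where $\theta$ is small. For the latter, all graphs of moderate slope over a given domain have the same energy, whereas any other competitor pays a penalty. The next lemma shows that this penalty controls the distance to a graph.

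\subsubsection{Technical Lemma}
The lemma is a Lipschitz approximation in the spirit of \cite{A1}. The maximal function argument is the one of Acerbi and Fusco \cite{AF}. We have no current at our disposal, so the usual bound on the variation comes from a connectedness property of slices.

Given a rectifiable set $S$ and $0<\delta\le1$, we let $S_g$ be the set of points where $T_xS$ exists and $j(T_xS)\ge\delta$, and we let $S_b=S\setminus S_g$. In integrals over $S$, we abbreviate $j(T_xS)$ and $A_{T_xS}$ as $j$ and $A_S$.

\begin{lem}\label{lem_tech}
For $0<\delta\le1$, there exists $K\ge\delta^{-1}$, depending only on $n$ and $\delta$, with the following property. Let $\Omega\subset\R^d$ be a bounded convex open set, let $u\colon\R^d\to\R^m$ be $\delta^{-1}$-Lipschitz and let $S$ be a rectifiable set spanning $\gr(u|_{\partial\Omega})$. Then $\int_Sj\dd\HH^d\ge\LL^d(\Omega)$. Set
\begin{equation*}
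\EE=\int_Sj\dd\HH^d-\LL^d(\Omega)+\HH^d(S_b).
\end{equation*}
There exists a $K$-Lipschitz map $v\colon\R^d\to\R^m$, equal to $u$ outside $\Omega$, such that for every continuous function $g\colon\R^{m\times d}\to\R$,
\begin{equation}\label{eq_tech}
\left|\int_{S_g}g(A_S)\,j\dd\HH^d-\int_\Omega g(Dv)\dd x\right|\le K\EE\sup_{\|A\|\le K}|g(A)|.
\end{equation}
\end{lem}
\begin{proof}
Here $C$ stands for various constants that depend only on $n$ and $\delta$. Let $\hat S=S\cup\gr(u|_{\R^d\setminus\Omega})$ and let $N(x)$ be the number of points of $S\cap\pi^{-1}(x)$. We have $N\ge\mathbf 1_\Omega$ by Lemma \ref{lem_onto}, and $\int N\dd x=\int_Sj\dd\HH^d$ by the area formula. This proves the first assertion. The measure
\begin{equation*}
\sigma=(N-\mathbf 1_\Omega)\LL^d+\pi_\#(\HH^d\mres S_b)
\end{equation*}
is non-negative and has total mass $\EE$. Since $\pi_\#(\HH^d\mres S_g)\le\delta^{-1}N\LL^d$, we have
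\begin{equation}\label{eq_push}
\pi_\#(\HH^d\mres\hat S)\le C(\LL^d+\sigma).
\end{equation}
Let $Y=\{x\notin\partial\Omega\mid N(x)=\mathbf 1_\Omega(x)\}$, so that $\LL^d\mres(\R^d\setminus Y)\le\sigma$. Above each $x\in Y$, the set $\hat S$ has a single point $(x,w(x))$. We set $\eta=2^{-d-3}$ and
\begin{equation*}
Z=\{x\in Y\mid\forall r>0,\ \sigma(B(x,r))\le\eta\,\LL^d(B(x,r))\}.
\end{equation*}
The Hardy--Littlewood maximal inequality gives $\LL^d(\R^d\setminus Z)\le C\EE$.

\emph{Step 1. We show that for distinct $x,z\in Y$,}
\begin{equation}\label{eq_slice}
|w(x)-w(z)|\le\HH^1(\hat S\cap\pi^{-1}([x,z])).
\end{equation}
It suffices to prove that $(x,w(x))$ and $(z,w(z))$ lie in the same connected component of the compact set $T=\hat S\cap\pi^{-1}([x,z])$. If not, $T$ is the union of two disjoint compact sets $T_-\ni(x,w(x))$ and $T_+\ni(z,w(z))$. We choose coordinates such that $x=-te_1$ and $z=te_1$, and we denote the first coordinate by $\pi_1$. On the closed set $\hat S\cap\pi^{-1}(\R e_1)$, we define
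\begin{equation*}
\varphi=\pm t-\pi_1\ \text{ on }T_\pm,\qquad\varphi=0\ \text{ where }|\pi_1|\ge t.
\end{equation*}
These three closed domains overlap only at the two points above $x$ and $z$, where the formulas agree. So $\varphi$ is continuous and bounded, and it has a bounded continuous extension to $\hat S$. The map $\pi+\varphi e_1$ does not vanish on $\hat S$. This contradicts Lemma \ref{lem_onto}(a).

\emph{Step 2. We show that for $x\in Z$ and $r>0$,}
\begin{equation}\label{eq_most}
\LL^d(\{z\in Y\cap B(x,r)\mid|w(z)-w(x)|\le Cr\})\ge(1-2\eta)\LL^d(B(x,r)).
\end{equation}
For $e\in\mathbf S^{d-1}$, let $\ell(e)=\HH^1(\hat S\cap\pi^{-1}([x,x+re]))$. We apply the coarea formula to the map $(\pi-x)/|\pi-x|$, on the part of $\hat S$ above each dyadic annulus around $x$. Using (\ref{eq_push}) and $x\in Z$, we obtain
\begin{equation*}
\int_{\mathbf S^{d-1}}\ell\dd\HH^{d-1}\le C\sum_{k\ge0}(2^{-k}r)^{1-d}\,\HH^d\left(\hat S\cap\pi^{-1}(\overline B(x,2^{-k}r))\right)\le Cr.
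\end{equation*}
By the Markov inequality, $\ell(e)\le Cr$ outside a proportion $\eta$ of the directions. In addition, $B(x,r)\setminus Y$ occupies at most a proportion $\eta$ of $B(x,r)$. Then (\ref{eq_most}) follows from (\ref{eq_slice}).

\emph{Step 3. We build $v$.} Let $x\in Z$, $x'\ne x$ and $r=2|x-x'|$. The ball $B'=B(x',\frac r2)$ lies in both $B(x,r)$ and $B(x',r)$, and it occupies a proportion $2^{-d}=8\eta$ of each.

If $x'\in Z$, some point $z\in B'$ belongs to the sets of (\ref{eq_most}) for both $x$ and $x'$. Hence $|w(x)-w(x')|\le Cr$. If $x'\notin\Omega$, at least half of $B'$ lies outside $\overline\Omega$ by convexity. So some point $z\in B'\setminus\overline\Omega$ belongs to the set of (\ref{eq_most}) for $x$. As $w(z)=u(z)$, we get $|w(x)-u(x')|\le Cr$.

Thus the map equal to $w$ on $Z\cap\Omega$ and to $u$ outside $\Omega$ is $C$-Lipschitz. We let $v$ be a $C$-Lipschitz extension of it to $\R^d$.

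\emph{Step 4. We prove (\ref{eq_tech}).} Let $Z'=(Z\cap\Omega)\setminus\pi(S_b)$, so that $\LL^d(\Omega\setminus Z')\le C\EE$. The set $S'=S\cap\pi^{-1}(Z')$ is included in $S_g$ and it is the graph of $v$ over $Z'$. The tangent planes of $S$ and $\gr(v)$ agree almost everywhere on $S'$, whence
\begin{equation*}
\int_{S'}g(A_S)\,j\dd\HH^d=\int_{Z'}g(Dv)\dd x.
\end{equation*}
Moreover, $\int_{S\setminus S'}j\dd\HH^d=\int_Sj\dd\HH^d-\LL^d(Z')\le C\EE$. Since $\|A_S\|\le\delta^{-1}$ on $S_g$, we obtain (\ref{eq_tech}) for $K$ large enough.
\end{proof}

\subsubsection{Proof of the Extension Theorem}
\begin{proof}
We set $\theta=\frac13(1+R^2)^{-d/2}$ and $\delta=\frac16\theta$. Thus $R\le\delta^{-1}$, and $j(V)\ge3\theta$ when $\|A_V\|\le R$. Let $K$ be given by Lemma \ref{lem_tech}. We take any $M>0$ such that
\begin{equation}\label{eq_M}
\delta M\ge2K\sup_{\|A\|\le K}|f(A)|.
\end{equation}
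In particular, $|f(A)|\le\frac12M$ for $\|A\|\le K$.

\emph{Step 1. We define $\Phi$.} Let $\chi$ be the convolution of $\max\{1,t\}$ with an even mollifier supported in $[-\frac12,\frac12]$. It is smooth and convex, and $\chi(t)\ge\max\{1,t\}$ with equality outside $\mathopen]\frac12,\frac32\mathclose[$. We set $\Phi=\theta M\,\chi\circ s$, where
\begin{equation*}
s(V)=
\begin{cases}
\dfrac{j(V)\,(M+f(A_V))}{\theta M}&\text{if }j(V)\ge\delta,\\[2mm]
\frac12&\text{if }j(V)<\delta.
\end{cases}
\end{equation*}
Where $j\ge\delta$, we have $\frac{j}{2\theta}\le s\le\frac{3j}{2\theta}$. So $s(V)\ge\frac32$ when $\|A_V\|\le R$, which gives (i). We also see that $s\le\frac12$ on $\{j<2\delta\}$, so $\Phi$ is constant there. This gives the continuity of $\Phi$ and (ii).

\emph{Step 2. For $\Omega$, $u$, $S$ and $v$ as in Lemma \ref{lem_tech}, we show that}
\begin{equation}\label{eq_key}
\theta M\int_Ss(T_xS)\dd\HH^d\ge\int_\Omega(M+f(Dv))\dd x+\tfrac12\delta M\EE.
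\end{equation}
The left-hand side equals
\begin{equation*}
M\left(\int_{S_g}j\dd\HH^d+3\delta\,\HH^d(S_b)\right)+\int_{S_g}f(A_S)\,j\dd\HH^d.
\end{equation*}
As $j<\delta$ almost everywhere on $S_b$, the quantity in parentheses is at least
\begin{equation*}
\int_Sj\dd\HH^d+2\delta\,\HH^d(S_b)\ge\LL^d(\Omega)+\delta\EE.
\end{equation*}
By (\ref{eq_tech}) and (\ref{eq_M}), the other term is at least $\int_\Omega f(Dv)\dd x-\frac12\delta M\EE$. This proves (\ref{eq_key}).

Property (iv) follows. Indeed, we extend $u$ to an $R$-Lipschitz map on $\R^d$. As $\Phi\ge\theta Ms$ and $u$ is a minimizer, every competitor $S$ satisfies
\begin{equation*}
\II_\Phi(S)\ge\int_\Omega(M+f(Dv))\dd x\ge\int_\Omega(M+f(Du))\dd x=\II_\Phi(\gr(u|_\Omega)).
\end{equation*}

\emph{Step 3. We prove the ellipticity and (iii).} Let $D$ be a disk in a plane $V\in G(d,n)$, let $S$ be a rectifiable set spanning $\partial D$ and let $\Delta=\HH^d(S)-\HH^d(D)\ge0$. If $j(V)<\delta$, then $\Phi(V)=\theta M=\min\Phi$ and (\ref{eq_ell}) holds with $c=\theta M$.

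Assume that $j(V)\ge\delta$ and let $t\mapsto at+b$ be the tangent line of $\chi$ at $s_0=s(V)>0$. We have $0\le a\le1$, and $b\ge0$ because $\chi(s_0)\ge s_0$. We also have $a+b\ge\frac23$: either $s_0\ge\frac32$ and $a=1$, or $1\le as_0+b\le\frac32(a+b)$. By convexity, $\Phi\ge\theta M(as+b)$ with equality at $V$. We apply (\ref{eq_key}) with $u(x)=A_Vx$ and $\Omega=\pi(D)$. Since $\theta Ms_0\HH^d(D)=\LL^d(\Omega)(M+f(A_V))$, we get
\begin{equation*}
\II_\Phi(S)-\II_\Phi(D)\ge a\left(\int_\Omega(f(Dv)-f(A_V))\dd x+\tfrac12\delta M\EE\right)+b\,\theta M\Delta.
\end{equation*}
The right-hand side is non-negative by quasiconvexity, so $\Phi$ is elliptic.

If $f$ is strongly quasiconvex, the integral is at least $\gamma\int_\Omega|Dv-A_V|^2$. On the other hand, we apply (\ref{eq_tech}) with $g=J$ and we expand $J$ to second order at $A_V$. The linear term has integral zero because $v=u$ on $\partial\Omega$. Hence
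\begin{equation*}
\Delta\le\int_\Omega(J(Dv)-J(A_V))\dd x+C\EE\le C\int_\Omega|Dv-A_V|^2\dd x+C\EE,
\end{equation*}
where $C$ depends only on $n$ and $R$. As $a+b\ge\frac23$, we obtain (\ref{eq_ell}) with a constant $c>0$ independent of $D$ and $S$.
\end{proof}

\section{Applications}
\subsection{Direct Method}
We recall the direct method of \cite[Corollary 4.1]{Lab}. It concerns an admissible energy $\II$ in an open set $X$ and a class $\mathcal C$ of closed subsets of $X$ which is stable under deformations, with $\inf_{\mathcal C}\II<\infty$. It says that, along a subsequence of any minimizing sequence, $\II\mres E_k\rightharpoonup\II\mres E$, where $E$ is a coral minimal set and $\II(E)\le\inf_{\mathcal C}\II$.

\begin{cor}[Direct Method]\label{cor_direct}
Let $\Phi$ be an integrand such that $\max\Phi\le\kappa_n\min\Phi$.
\begin{enumerate}[label=(\roman*)]
\item The quasiconvex envelope of $F_\Phi$ is $F_\Psi$ for an elliptic integrand $\Psi$. For every flat disk $D$, the infimum of $\II_\Phi$ over the sets spanning $\partial D$ is $\II_\Psi(D)$.
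\item If $F_\Phi$ is quasiconvex, then $\II_\Phi$ is an admissible energy, so the direct method applies to it.
\item If $F_\Phi$ is not quasiconvex, there exist an open set $X$, a class $\mathcal C$ stable under deformations and a minimizing sequence for which the support $E$ of the weak limit satisfies $\II_\Phi(E)>\inf_{\mathcal C}\II_\Phi$.
\end{enumerate}
\end{cor}
\begin{proof}
(i) By Dacorogna's formula \cite[Chapter 6]{Dac}, the envelope at $A$ is the infimum of the averages of $F_\Phi(A+D\varphi)$ over a bounded domain, where $\varphi$ vanishes on the boundary. By a change of variables, it inherits the relation $F(AL)=|\det L|F(A)$ for $L\in GL(d)$. It lies between $F_{\min\Phi}$ and $F_\Phi$ because constant integrands are elliptic. So it is of the form $F_\Psi$ with $\min\Phi\le\Psi\le\Phi$. Theorem \ref{thm_equiv} applies to $\Psi$ and gives $\II_\Phi(S)\ge\II_\Psi(S)\ge\II_\Psi(D)$ for all $S$ spanning $\partial D$. Conversely, Dacorogna's formula provides parametrized disks whose energy is arbitrarily close to $\II_\Psi(D)$.

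(ii) The first two axioms of \cite[Definition 1.9]{Lab} hold for every continuous integrand. The third is the comparison of a disk $D$ with the compact sets $S$ of finite measure which admit no Lipschitz map into $\partial D$ fixing $\partial D$. For such a set, $S\cup\partial D$ spans $\partial D$, since a continuous retraction could be approximated by a Lipschitz one. So the axiom is Theorem \ref{thm_equiv}(iii).

(iii) We can assume that $\Psi(P)<\Phi(P)$. Let $T=[0,1]^d\subset P$, let $\partial T$ be its relative boundary and let $X=\R^n\setminus\partial T$. Let $\mathcal C$ be the class of sets $u(T)\cap X$, where $u\colon T\to\R^n$ is Lipschitz and $u=\mathrm{id}$ on $\partial T$. If $D\subset P$ is a disk containing $T$, the set $u(T)\cup\overline{D\setminus T}$ spans $\partial D$. The ellipticity of $\Psi$ gives $\inf_{\mathcal C}\II_\Phi\ge\Psi(P)$.

We choose Lipschitz maps $\varphi_k$ vanishing on $\partial T$ such that $\int_TF_\Phi(\mathrm{id}+D\varphi_k)\to\Psi(P)$, and we extend them periodically. We set $u_k(x)=x+N_k^{-1}\varphi_k(N_kx)$, where the integers $N_k$ are so large that $u_k\to\mathrm{id}$ uniformly. The sets $u_k(T)\cap X$ form a minimizing sequence and the infimum is $\Psi(P)$. They converge to $T$ and their projections cover the interior of $T$. Hence every weak limit in $X$ has support $T\setminus\partial T$, whose energy is $\Phi(P)$.
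\end{proof}

\subsection{Polyconvexity}
We first obtain a sufficient condition for ellipticity which can be checked in finite dimension.

\begin{cor}\label{cor_norm}
Let $\mathcal N$ be a norm on $\Lambda^d\R^n$ and let $\Phi(V)=\mathcal N(\xi_V)$, where $\xi_V$ is a unit simple vector spanning $V$. If $\max\Phi\le\kappa_n\min\Phi$, then $\Phi$ is elliptic. In all cases, $\Phi+t$ is uniformly elliptic for $t>(\kappa_n-1)^{-1}\max\Phi$.
\end{cor}
\begin{proof}
For $t\ge0$, the Lagrangian $F_{\Phi+t}$ is a convex function of the $d\times d$ minors, so it is quasiconvex. We apply Theorem \ref{thm_equiv} to $\Phi$ in the first case, and to $\Phi+(\kappa_n-1)^{-1}\max\Phi$ in the second.
\end{proof}

On the other hand, polyconvexity is not necessary for ellipticity.

\begin{cor}\label{cor_poly}
For all $2\le d\le n-2$, there exists a real-analytic, uniformly elliptic integrand on $G(d,n)$ which is not polyconvex. It does not satisfy the atomic condition.
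\end{cor}
\begin{proof}
Alibert and Dacorogna found a quasiconvex function $f_0\colon\R^{2\times2}\to\R$ which is not polyconvex \cite{AD}. We define $f$ on $\R^{m\times d}$ by applying $f_0$ to the upper left block. It is quasiconvex by the Fubini theorem.

Let $\xi(A)\in\Lambda^d\R^n$ be the wedge product of the vectors $(e_i,Ae_i)$. Up to signs, its coordinates are $1$ and the minors of $A$. The failure of polyconvexity of $f_0$ is witnessed by finitely many matrices \cite[Chapter 5]{Dac}. Completing them with zeros, we obtain $A_0,\ldots,A_k\in\R^{m\times d}$ and $\lambda_1,\ldots,\lambda_k\ge0$ such that
\begin{equation*}
\xi(A_0)=\sum_{i\geq 1}\lambda_i\xi(A_i)\quad\text{and}\quad f(A_0)>\sum_{i\geq 1}\lambda_if(A_i).
\end{equation*}
In particular, $\sum\lambda_i=1$. Theorem \ref{thm_ext}, with $R\geq\max_i\|A_i\|$, gives an elliptic integrand $\Phi$ such that
\begin{equation}\label{eq_notpoly}
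f_\Phi(A_0)>\sum_{i\geq 1}\lambda_if_\Phi(A_i).
\end{equation}
This inequality excludes polyconvexity, and it persists for integrands which are uniformly close to $\Phi$.

Let $c>0$ and let $p\ge0$ be a polynomial on $SO(n)$ of integral $1$. We set
\begin{equation*}
\Phi_1(V)=c+\int_{SO(n)}p(g)\,\Phi(g^{-1}V)\dd g.
\end{equation*}
The integral is an average of elliptic integrands, so $\Phi_1$ is uniformly elliptic. By the invariance of the Haar measure, $g\mapsto\Phi_1(gP)$ is a polynomial, so $\Phi_1$ is real-analytic. If $c$ is small and $p$ is concentrated near the identity, $\Phi_1$ satisfies (\ref{eq_notpoly}). Finally, the atomic condition implies polyconvexity by \cite{DLY}.
\end{proof}

For this integrand, the existence and regularity theory of Almgren applies to sets. Yet Allard's rectifiability theorem fails, by \cite{DDG}, and some flat disk is not minimizing among real chains, by \cite{BI}.

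\end{document}
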